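\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,tikz,hyperref}

\newcommand\FO{FO\xspace}
\newcommand\EFO{$\exists$FO\xspace}
\newcommand\ca[1]{{\mathcal{#1}}}
\newcommand\ltr{<_{\mathrm{row}}}
\newcommand\ltc{<_{\mathrm{col}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\title{Existential FO model checking of hereditary graph classes:\\ a complete dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The hereditary graph classes with fixed-parameter tractable first-order (FO)
model checking have recently been identified as the monadically dependent ones.
For existential FO, or equivalently for induced subgraph isomorphism, the
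boundary lies elsewhere: permutation graphs are not monadically dependent, and
yet they are tractable. We determine this boundary for all hereditary classes.
We give one algorithm, correct on all graphs, such that on every hereditary class
either this algorithm runs in time $f(|\phi|)\cdot n^{10}$, or the problem is
$W[1]$-hard. The two cases are separated by explicit families of forbidden induced
subgraphs. As consequences, we obtain infinitely many classes on which
existential FO is tractable and full FO is not, we show that permutation graphs
are the only such class closed under substitution, and we prove hardness for very
restricted {\em circular-arc, unit-box and unit-disk graphs}.
\end{abstract}

\section{Introduction}\label{sec:intro}

A model checking algorithm solves a whole family of problems at once. For
{\em first-order logic} (\FO), it receives a graph $G$ and a sentence $\phi$ and
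decides whether $G\models\phi$. The goal is to improve the brute-force time
$|V(G)|^{O(|\phi|)}$ to $f(|\phi|)\cdot|V(G)|^{O(1)}$, that is, to achieve
{\em fixed-parameter tractability} (FPT). This is not expected to be possible on
all graphs, and one asks on which graph classes it is.

For full \FO, the answer is now known on all hereditary classes. After the sparse
case had been settled by Grohe, Kreutzer and Siebertz~\cite{GKS}, attention
turned to dense graphs. Hlin\v en\'y, Pokr\'yvka and Roy~\cite{HPR} found
tractable and hard cases among geometric graphs, and proposed permutation graphs
as a test case for the general hereditary problem. Twin-width~\cite{BKTW} and
monadic stability~\cite{DEMMPT} followed. Finally, Dreier, M\"ahlmann and
Toru\'nczyk proved that \FO model checking is FPT on every {\em monadically
dependent} class (\cite{DMT26}, building on~\cite{DMPT}), and that it is
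$AW[*]$-hard on every other hereditary class~\cite{DMT24}.

This does not settle the most basic fragment of \FO, the {\em existential} one
(\EFO). Its model checking problem is equivalent to {\em induced subgraph
isomorphism} parameterized by the size of the pattern. The problem is
$W[1]$-hard on interval graphs~\cite{MS} and on circle graphs~\cite{HPR}. The
case of permutation graphs was asked about in~\cite{HPR}, and it is in fact FPT:
a $k$-vertex graph is represented by at most $k!$ permutations, and each of them
can be searched for with the algorithm of Guillemot and Marx~\cite{GM}. Since
permutation graphs are not monadically dependent, \EFO has a boundary of its own.
Moreover, permutation graphs become hard once vertex labels are
allowed~\cite{HPR}. Hence this boundary cannot be described by any of the usual
notions of the area, which are all insensitive to labels. The most general
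classification known to us is that of Dreier et al.~\cite{DEMMPT}. It covers the
classes excluding a half-graph, on which the two boundaries coincide.

\medskip
We classify all hereditary classes (Theorem~\ref{thm:main}). We define {\em tame}
classes by forbidding certain families of induced subgraphs, and we prove that
{\em \EFO model checking is FPT on every tame class and $W[1]$-hard on every other
hereditary class}. The positive part is achieved by a single algorithm which is
correct on all graphs and knows nothing about the class
(Theorem~\ref{thm:algo}).

Informally, the criterion is as follows. By~\cite{DMT24}, the obstructions to
monadic dependence are grid-like graphs of four kinds. Two kinds are unordered,
and these always cause hardness. In the other two, the rows and columns are
linearly ordered. A tame class may contain arbitrarily large ordered
obstructions, provided that the centre of each of them lies, as far as any
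bounded number of vertices can tell, in a module of the same shape.

On the algorithmic side we use the irrelevant vertex technique of Robertson and
Seymour~\cite{RS}. Starting from a small seed, we grow a sequence of approximate
modules which certifies that a vertex can be deleted. When no large obstruction
is left, we call the algorithm of~\cite{DMT26}. The observation that a large
ordered grid contains every small pattern of its kind is the one used
in~\cite{GM}. The new difficulties are that our grids sit inside an arbitrary
graph, and that they have to be found without a model checking algorithm for
that graph. On the hardness side (Theorem~\ref{thm:hard}), we show that any
failure of the criterion yields a vertex which acts as a label. We then encode a
two-coloured variant of permutation pattern matching.

\medskip
Lastly, we apply the criterion. Permutation graphs turn out to be one of
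infinitely many minimal classes on which \EFO is easier than \FO
(Corollary~\ref{cor:minimal}), and the only class of this sort that is closed
under substitution (Corollary~\ref{cor:subst}). The generic hardness theorem
of~\cite{HPR} for geometric graphs extends to unlabelled \EFO for every class
that misses some permutation graph (Corollary~\ref{cor:geom}).

\section{Preliminaries}\label{sec:prelim}

\subparagraph{Graphs and permutations.}
Graphs are finite, simple and unlabelled. An {\em embedding} is an isomorphism
onto an induced subgraph, and $G$ {\em contains} $H$ if $H$ embeds in~$G$. A
class is {\em hereditary} if it is closed under induced subgraphs. A vertex $y$
{\em splits} a set $X$ if it has both a neighbour and a non-neighbour in
$X\setminus\{y\}$.

A {\em permutation} is a finite set of points with two linear orders $\ltr$ and
$\ltc$. Its graph joins the pairs on which the orders agree, and the graphs
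arising in this way are the {\em permutation graphs}. A permutation is
{\em simple} if no proper subset of at least two points is an interval in both
orders. A {\em forcing sequence} in a graph is a sequence of oriented edges in
which every step replaces one end of the edge by a vertex not adjacent to that
end. The following facts are classical; see~\cite{Gallai,Golumbic,HP}.

\begin{prop}\label{prop:gallai}
a) $G$ is a permutation graph if and only if neither $G$ nor its complement has a
forcing sequence leading from some $(u,v)$ to $(v,u)$.
\\b) Let $P$ be a simple permutation with at least four points. The complement of
its graph is connected. Every pair of linear orders on $P$ defining the same
graph arises from $(\ltr,\ltc)$ by possibly swapping the two orders and possibly
reversing both.
\end{prop}

We often use the bipartite {\em Ramsey theorem}: for all $c,m$ there is a
computable $M$ such that every $c$-colouring of a product of two $M$-element sets
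is constant on a product of two $m$-element subsets. By repetition, it applies to
the four products $I_\mu\times J_\nu$, $\mu,\nu\in\{1,2\}$, simultaneously.

\subparagraph{FO logic.}
An \EFO sentence has the form $\exists x_1,\dots,x_k\,\psi$ with $\psi$
quantifier-free. Its truth in $G$ depends only on which graphs with at most $k$
vertices are contained in~$G$. Thus \EFO model checking is FPT on a class if and
only if induced subgraph isomorphism is \cite[Proposition~4.3]{HPR}.

A {\em transduction} takes a fixed number of copies of a structure, labels the
elements arbitrarily, and defines a graph on a subset of them by fixed \FO
formulas. A class is {\em monadically dependent} if no transduction produces all
graphs from it. The next statement holds since pattern-avoiding permutations have
bounded twin-width, and transductions preserve this property.

\begin{thm}[\cite{GM,BKTW}]\label{thm:tww}
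Every graph class obtained by a transduction from the permutations avoiding a
fixed subpermutation is monadically dependent.
\end{thm}

\subparagraph{Parameterized model checking.}
As in~\cite{DMT26}, FPT means that one algorithm runs in time
$f(|\phi|)\cdot n^{O(1)}$ on $n$-vertex graphs, where $f$ need not be computable.
Subscripts of $O$ list what the hidden constant depends on.

\begin{thm}[{\cite[Theorem~1.1]{DMT26}}]\label{thm:DMT}
There is an algorithm $\ca A$ for \FO model checking of all graphs which, on
every monadically dependent class $\ca D$, runs in time $O_{\ca D,\phi}(n^4)$.
\end{thm}

\subparagraph{Parameterized hardness.}
A class is {\em edge-stable} if, for some $m$, none of its graphs has vertices
$u_1,\dots,u_m,v_1,\dots,v_m$ such that $u_iv_j$ is an edge exactly when $i\le j$.

\begin{thm}[{\cite[Theorem~2]{DEMMPT}}]\label{thm:stable}
On every hereditary edge-stable class that is not monadically dependent, \EFO
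model checking is $W[1]$-hard.
\end{thm}

An instance of {\em binary CSP} has variables $1,\dots,h$ ranging over a finite
set of integers, and $q$ constraints $(t_u,t_v)\in R_{uv}$ on their values, where
$u\ne v$. We assume at most one constraint for each pair, and that each variable
occurs in a constraint. Satisfiability is $W[1]$-hard with respect to~$q$, as it
includes the clique problem. By Marx~\cite{Marx}, it cannot be decided in time
$f(q)\cdot n^{o(q/\log q)}$ unless the Exponential Time Hypothesis (ETH) fails.

\section{Crossings and Tame Classes}\label{sec:crossings}

\subsection{Definitions and the main result}

Let $r\ge1$, and let $I$ (the {\em rows}) and $J$ (the {\em columns}) be finite
linear orders. Take {\em roots} $a_i$ and $b_j$, and disjoint paths
$\pi_{ij}=p^1_{ij}\dots p^r_{ij}$, for $i\in I$ and $j\in J$. The roots $a_i$
form {\em layer}~$0$, the vertices $p^\ell_{ij}$ form layer~$\ell$, and the roots
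$b_j$ form layer $r+1$. Following~\cite{DMT24}, we add edges in one of three ways.
\begin{itemize}\parskip0pt
\item The {\em star $r$-crossing} has the edges $a_ip^1_{ij}$ and $b_jp^r_{ij}$.
\item In the {\em clique $r$-crossing}, moreover, the neighbourhood of each root
is made a clique.
\item The {\em half-graph $r$-crossing} has the edges $a_ip^1_{i'j}$ for
$i\le i'$, and $b_jp^r_{ij'}$ for $j\le j'$.
\end{itemize}
To {\em flip} such a graph by a symmetric $0/1$ matrix $F$ means to complement
the adjacency between layers $\ell$ and $\ell'$ (possibly equal) whenever
$F(\ell,\ell')=1$. The {\em comparability grid} has vertices $p_{ij}$, adjacent
when they are comparable in the product order of $I\times J$. Each of these
graphs has {\em order} $m$ if $|I|=|J|=m$.

A {\em type} $\tau$ is either the {\em grid type}, or a pair $(r,F)$ with
$F(0,1)=F(r,r+1)=0$. A {\em $\tau$-crossing} is, respectively, a comparability
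grid or a half-graph $r$-crossing flipped by~$F$. For the grid type we put $r=1$;
there is only layer~$1$, and $\pi_{ij}$ is the vertex $p^1_{ij}=p_{ij}$.
Restricting the rows and columns gives a {\em subcrossing}. Exchanging rows with
columns and numbering the layers backwards turns a $\tau$-crossing into a
crossing of the {\em transposed} type~$\tau^T$.

The condition on $F$ loses nothing. A flip between layers $0$ and $1$ is undone
by reversing the rows and shifting the roots $a_i$ by one, at the cost of one
row, and the same holds for columns. So the characterization of~\cite{DMT24}
reads as follows.

\begin{thm}[\cite{DMT24}]\label{thm:patterns}
A class is monadically dependent if and only if, for every $r$, the flipped star
and clique $r$-crossings contained in its graphs have bounded order and, for
every type $\tau$, the $\tau$-crossings contained in its graphs have bounded
order.
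\end{thm}

A vertex set is {\em layered} if each of its vertices is assigned a layer. A
{\em $\tau$-graph} is a graph on a layered set which has a layer-preserving
embedding in a $\tau$-crossing. We write $\ca X_\tau$ for the class of
$\tau$-graphs with the layers forgotten. A {\em $\tau$-module} of $G$ is a
layered set $U\subseteq V(G)$ such that $G[U]$ is a $\tau$-graph and no vertex
outside $U$ splits a layer of~$U$. It is a $\tau$-module {\em around} a layered
set $S$ if $S\subseteq U$ and the layers agree on~$S$. For the grid type, this is
an ordinary module inducing a permutation graph (see Lemma~\ref{lem:basic}).

Consider $\tau$-crossings whose rows are cut into two intervals $I_1<I_2$ and
whose columns are cut into $J_1<J_2$. The four subcrossings on
$I_\mu\times J_\nu$ are the {\em quadrants}. A {\em frame} $\Phi$ of type $\tau$
is a graph on a finite set $Z$, together with a rule saying, for each $z\in Z$
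and each layer of each quadrant, whether $z$ is adjacent to all of it or to none
of it. (A layer of roots shared by two quadrants gets only one value.) Let
$\Phi[m]$ be the graph obtained by attaching $Z$ in this way to the crossing with
$|I_1|=|I_2|=|J_1|=|J_2|=m$, and let $\ca C_\Phi$ be the class of graphs
contained in some $\Phi[m]$. The frame is {\em plain} if every $\Phi[m]$ has a
$\tau$-module around its crossing, and it is {\em marked} otherwise. See
Figure~\ref{fig:frame}.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.42]
\fill[gray!25] (0.6,0.6) rectangle (3.4,3.4);
\fill[gray!25] (-0.6,-0.6) rectangle (-3.4,-3.4);
\foreach \u in {-3,-2,-1,1,2,3} {\foreach \w in {-3,-2,-1,1,2,3} {\fill (\u,\w) circle (3pt);}}
\draw (0,0) -- (5,0);
\begin{scope}[shift={(6.2,0)}]
\draw (180:1.2) -- (252:1.2) -- (324:1.2) -- (36:1.2) -- (108:1.2) -- cycle;
\foreach \w in {36,108,180,252,324} {\fill[red] (\w:1.2) circle (5pt);}
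\end{scope}
\fill[red] (0,0) circle (5pt);
\node[left] at (0,0) {$x$};
\end{tikzpicture}
\caption{A marked frame of the grid type, with $Z$ in red. The vertex $x$ is
adjacent to the shaded quadrants; edges of the grid are not drawn. A module
containing the grid contains $x$, and then the whole $C_5$, which is not a
permutation graph. Cycles are attached in this way in the hardness proof for
circle graphs in~\cite{HPR}.}
\label{fig:frame}
\end{figure}

A hereditary class $\ca C$ is {\em tame} if
\begin{itemize}\parskip0pt
\item[(T1)] for every $r$, the flipped star and clique $r$-crossings in $\ca C$
have bounded order, and
\item[(T2)] for every marked frame $\Phi$ there is $m$ such that
$\Phi[m]\notin\ca C$.
\end{itemize}
Every monadically dependent hereditary class is tame by
Theorem~\ref{thm:patterns}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\ca C$ be a hereditary graph class. If $\ca C$ is tame, then \EFO model
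checking and induced subgraph isomorphism are FPT on $\ca C$. Otherwise both are
$W[1]$-hard on $\ca C$, the latter under Turing reductions.
\end{thm}

The two halves are proved in Sections~\ref{sec:tract} and~\ref{sec:hard}.

\subsection{Basic properties of crossings}

In a crossing of type $(r,F)$, we call consecutive vertices of a path $\pi_{ij}$
{\em partners}, and we call $\{0,1\}$ and $\{r,r+1\}$ the {\em chain pairs} of
layers. The following properties are immediate, and are inherited by
$\tau$-graphs.
\begin{itemize}\parskip0pt
\item[(C1)] In a chain pair, the neighbourhoods of the vertices of one layer in
the other layer are pairwise comparable by inclusion.
\item[(C2)] If $\{\ell,\ell'\}$ is not a chain pair (possibly $\ell=\ell'$), then
the adjacency of distinct vertices of these layers is $F(\ell,\ell')$, except
that it is the opposite for partners. Partners occur only between layers $\ell$
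and $\ell+1$ with $1\le\ell<r$, and there they form a matching.
\end{itemize}
In particular, a vertex of layer $\ell$ can split only the layers $\ell\pm1$.

\begin{lem}\label{lem:basic}
a) For the grid type, the $\tau$-graphs are the permutation graphs.
\\b) For $\tau=(r,F)$, a layered graph is a $\tau$-graph if all its induced
subgraphs with at most four vertices are.
\\c) Every $\tau$-graph with at most $k$ vertices has a layer-preserving
embedding in the $\tau$-crossing of order~$k$.
\end{lem}
\begin{proof}
a) The comparability grid is the graph of the {\em grid permutation}, given by
the two lexicographic orders on $I\times J$. Conversely, the graph of a
permutation is induced by the entries of its permutation matrix.

b) A violation of (C1) or (C2) involves at most four vertices. If there is none,
the partner relation cuts the layers $1,\dots,r$ into paths. Give each of these
paths its own row and column, and each root its own row or column. By (C1), the
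rows and the columns can be ordered so that the roots get the right neighbours.

c) Remove the unused rows and columns.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $\tau=(r,F)$, and let $f$ embed a $\tau$-crossing of order at least $3$ in a
$\tau$-crossing so that every layer $\ell$ is mapped into a single layer
$\sigma(\ell)$. Then $f$ maps each path $\pi_{ij}$ onto such a path, and either
$\sigma(\ell)=\ell$ for all $\ell$ ($f$ is {\em straight}), or
$\sigma(\ell)=r+1-\ell$ for all $\ell$ ($f$ is {\em reversed}). In the latter
case $\tau=\tau^T$.
\end{lem}
\begin{proof}
The root $a_2$ has at least three neighbours and three non-neighbours in
layer~$1$. By (C2), $\{\sigma(0),\sigma(1)\}$ is a chain pair, and so is
$\{\sigma(r),\sigma(r+1)\}$ by symmetry. If $r=1$, then $a_2$ and $b_2$ have
incomparable neighbourhoods in layer~$1$. Thus $\sigma(0)\ne\sigma(2)$ by (C1),
and so $\sigma(1)=1$.

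Let $r\ge2$ and $1\le\ell<r$. Layers $\ell$ and $\ell+1$ are joined by a perfect
matching of size at least $9$, or by its bipartite complement. By (C1) they are
not mapped to a chain pair, and so by (C2) partners are mapped to partners. Hence
each $\pi_{ij}$ is mapped injectively into, and thus onto, a path with $r$
vertices. This determines $\sigma$ on $1,\dots,r$ up to reversal, and the chain
pairs determine $\sigma(0)$ and $\sigma(r+1)$.

Finally, $F$ can be read off from pairs of non-partners. So it is invariant
under~$\sigma$.
\end{proof}

\begin{lem}\label{lem:minimal}
For every $\tau$ and $m$, the graphs of $\ca X_\tau$ containing no
$\tau$-crossing of order $m$ form a monadically dependent class.
\end{lem}
\begin{proof}
For the grid type this is immediate from Theorem~\ref{thm:tww}. Let $\tau=(r,F)$,
and let $G$ be an induced subgraph of a $\tau$-crossing which contains no
$\tau$-crossing of order~$m$. We encode $G$ in a permutation. Its points, called
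{\em pieces}, are the roots of $G$ and the maximal subpaths of the paths
$\pi_{ij}$ present in~$G$. A piece is {\em left} if it meets layer $0$ or~$1$,
{\em right} if it meets layer $r$ or $r+1$, and {\em full} if it is both. The
full pieces are the complete paths.

Order the left pieces by rows, a root coming first in its row. The roots cut the
other left pieces into {\em row gaps}. Adjacency between layers $0$ and $1$ can
be read off from this order, however we rearrange each gap. Define {\em column
gaps} of the right pieces in the same way. Sort the full pieces in each row gap
by their column gaps, and those in each column gap by their row gaps, breaking
ties by one fixed order. Then
\begin{equation}\label{eq:gaps}
\text{$\ltr$ and $\ltc$ agree on any two full pieces sharing a gap.}
\end{equation}
Append the non-left pieces to $\ltr$ and the non-right pieces to $\ltc$. We can
do this so that the two orders agree on the pieces that are only left, on those
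that are only right, and on those that are neither. A piece has at most $r$
vertices, and so $G$ is obtained from this permutation by a fixed transduction.

By Theorem~\ref{thm:tww}, it suffices to show that the permutation avoids a large
grid permutation. Otherwise, by the Ramsey theorem, it contains a $2m\times2m$
grid permutation whose points $q_{ij}$ are all of the same one of our four kinds.
The orders disagree on $q_{i,2}$ and $q_{i+1,1}$. So all the $q_{ij}$ are full,
and by \eqref{eq:gaps} some root of layer $0$ lies between $q_{i,2}$ and
$q_{i+1,1}$ in $\ltr$. It comes after all $q_{i'j}$ with $i'<i$ and before all
$q_{i'j}$ with $i'>i$. Take these roots for odd~$i$, the analogous roots of layer
$r+1$ for odd~$j$, and the paths $q_{ij}$ with $i,j$ even. They form a
$\tau$-crossing of order~$m$, a contradiction.
\end{proof}

\section{Tractability for Tame Classes}\label{sec:tract}

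\begin{thm}\label{thm:algo}
There is an algorithm for \EFO model checking of all graphs which, on every tame
class $\ca C$, runs in time $O_{\ca C,\phi}(n^{10})$.
\end{thm}

We first show that the layers of a $\tau$-module can be recovered from a small
part of it. We then derive a rule for deleting vertices which is safe in every
graph, and prove that in a tame class the rule applies whenever a large crossing
is present.

\subsection{Seeds and derivations}

Take rows $i<i'$ and columns $j<j'$ of a $\tau$-crossing. Their {\em seed} is the
layered set
$$
\begin{array}{ll}
\{p_{ij},p_{ij'}\} & \text{for the grid type,}\\
\pi_{ij'}\cup\pi_{i'j}\cup\{a_{i'},b_{j'}\} & \text{for $\tau=(1,F)$,}\\
\pi_{ij'}\cup\pi_{i'j} & \text{for $\tau=(r,F)$ with $r\ge2$.}
\end{array}
$$
A {\em $\tau$-seed} in a graph $G$ is any layered set inducing a copy of it. A
{\em derivation} from a $\tau$-seed $S$ is a layered set
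$S\cup\{y_1,\dots,y_e\}$ which induces a $\tau$-graph, and in which every $y_c$
splits a layer of $S\cup\{y_1,\dots,y_{c-1}\}$.

\begin{lem}\label{lem:reach}
In a $\tau$-crossing, let $K^\circ$ be the subcrossing on the rows strictly
between $i$ and $i'$ and the columns strictly between $j$ and $j'$. Starting from
the seed of $i,i',j,j'$, and adding in each round some vertices that split a
layer of the current set, one can obtain all of $K^\circ$ in $r+1$ rounds. No
vertex outside $K^\circ$ other than $a_{i'}$ needs to be added.
\end{lem}
\begin{proof}
For the grid type, every vertex of $K^\circ$ is adjacent to $p_{ij}$ and not to
$p_{ij'}$. Otherwise, $a_{i'}$ and the roots of $K^\circ$ split layer $1$ or $r$
of the seed, and so we have them after one round. Next, a vertex $p^1_{uv}$ of
$K^\circ$ splits $\{a_u,a_{i'}\}$, and $p^{\ell+1}_{uv}$ splits
$\{p^\ell_{uv},p^\ell_{ij'}\}$.
\end{proof}

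\begin{lem}\label{lem:force}
Every $\tau$-module around a $\tau$-seed $S$ is a $\tau$-module around each
derivation from~$S$.
\end{lem}
\begin{proof}
Let $U$ be the module and let $D\cup\{y\}$ be a derivation with the last
vertex~$y$. By induction, $U$ is a module around~$D$. Since $y$ splits some layer
$\ell$ of $D$, we have $y\in U$. It remains to show that at most one choice of
the layer of $y$ makes $D\cup\{y\}$ a $\tau$-graph. This is trivial for the grid
type. For $\tau=(r,F)$ the only candidates are $\ell\pm1$, and so we may assume
$1\le\ell\le r$.

Let $r\ge2$ and suppose that both choices work. By symmetry we may assume
$\ell<r$. When put in layer $\ell+1$, the vertex $y$ is the partner of some
$w\in D$ in layer~$\ell$. Hence $w$ has no partner in layer $\ell+1$ of~$D$, and
in particular $w\notin S$. Also, $w$ is the only vertex of layer $\ell$ of $D$
whose adjacency to $y$ differs from that of the two seed vertices of this layer.
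If $\ell>1$, the same argument shows that the same $w$ has no partner in layer
$\ell-1$ of~$D$. Then $w$ splits no layer of~$D$, which is impossible in a
derivation. If $\ell=1$, then $w$ must split layer~$0$; let $a$ be its neighbour
and $a'$ its non-neighbour there. These roots are not in $S$, and so they split
layer~$1$ of~$D$. Choose in that layer a non-neighbour $w^-$ of $a$ and a
neighbour $w^+$ of~$a'$. In every layer-preserving embedding in a crossing, the
row of $w$ is strictly between those of $w^-$ and~$w^+$. As $y$ treats $w$
differently from both $w^-$ and $w^+$, it cannot be in layer~$0$.

Let $r=1$, and let $L$ be layer $1$ of~$D$. Say that two vertices outside $L$
{\em conflict} if their neighbourhoods in $L$ are incomparable. Conflicting roots
lie in different layers by (C1), so it suffices to show that $y$ conflicts with a
root of~$D$. We prove this together with the invariant that the conflict graph on
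the roots of a derivation is connected. The invariant holds for~$S$. It survives
adding a vertex to layer~$1$, and adding a root which conflicts with an earlier
one. Now suppose that $N(y)\cap L$ is comparable with the neighbourhood in $L$ of
every root of~$D$. Two conflicting roots cannot lie on opposite sides of it. By
connectivity, $N(y)\cap L$ contains all these neighbourhoods or is contained in
all of them. Every vertex of $L$ has both a neighbour and a non-neighbour among
the roots of~$D$. Hence $N(y)\cap L$ is $L$ or empty, although $y$ splits~$L$.
\end{proof}

The next lemma is the only place where the algorithm relies on (T2).

\begin{lem}\label{lem:centre}
Let $\ca C$ be tame. For all $\tau,m,s$ there is $M$ with the following property.
Let $K$ be a $\tau$-crossing of order $2M+m$ in a graph $G\in\ca C$, and let
$K_0$ be the subcrossing on its $m$ middle rows and columns. Then, for every
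$X\subseteq V(G)$ with $|X|\le s$, the graph $G[V(K_0)\cup X]$ has a
$\tau$-module around~$K_0$.
\end{lem}
\begin{proof}
Let $Z=V(K_0)\cup X$. Its size is bounded in terms of $\tau,m,s$, and there are
finitely many frames of type $\tau$ within this bound. By (T2) we can fix $m'$
such that $\Phi[m']\notin\ca C$ for all the marked ones.

Let $I_1,I_2$ be the first and the last $M$ rows of $K$, and define $J_1,J_2$
likewise. Discard from them the rows and columns of the vertices of~$X$. Colour
each remaining pair $(i,j)$ by the adjacencies between $Z$ and the vertices of
$a_i,\pi_{ij},b_j$. If $M$ is large, the Ramsey theorem gives a subcrossing $K'$,
with $m'$ indices in each of the four sets, such that $G[V(K')\cup Z]$ is
$\Phi[m']$ for a frame $\Phi$ on~$Z$. This frame is plain, and so this graph has
a $\tau$-module $U$ around~$K'$.

Take a seed of $K'$ with $i\in I_1$, $i'\in I_2$, $j\in J_1$ and $j'\in J_2$.
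Apply Lemma~\ref{lem:reach} to the subcrossing of $K$ on these indices and those
of $K_0$. It gives a derivation inside $V(K')\cup V(K_0)$ which includes $K_0$
with its layers. By Lemma~\ref{lem:force}, $U$ is a module around~$K_0$, and
$U\cap Z$ is as required.
\end{proof}

\subsection{Deleting irrelevant vertices}

Fix $k\ge3$, an upper bound on the number of variables of~$\phi$. For a type
$\tau$, put $d=r+k+1$. Using the Ramsey theorem, compute $m=m(\tau,k)\ge k$ such
that, for every assignment of layers to the vertices of a $\tau$-crossing of
order $m$, some subcrossing of order $k$ has a constant assignment on each of its
own layers. For an integer $t$, the {\em rule} $\ca R(\tau,t)$ processes an
$n$-vertex graph $G$ as follows.

\begin{enumerate}
\item {\em List seeds.} If $r\le2$, list all $\tau$-seeds; they have at most four
vertices. If $r\ge3$, list the $\tau$-seeds $S$ such that no vertex outside $S$
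splits a layer $\ell$ of $S$ with $1<\ell<r$. In such a seed, exactly four
vertices of $G$ split layer~$\ell$, and they form the layers $\ell\pm1$. So these
seeds are found by guessing layer $2$ and branching in a bounded number of ways.
Perform the next steps for each listed seed~$S$.

\item {\em Grow the seed.} We build layered sets
$S=U_0\subseteq U_1\subseteq\dots\subseteq U_d$, and a derivation $D(y)\ni y$ for
each of their vertices. Put $D(y)=S$ for $y\in S$. The set $U_{j+1}\setminus U_j$
consists of all $y\notin U_j$ that split a layer of~$U_j$. For such $y$, choose
two vertices $w,w'$ of that layer such that $y$ splits $\{w,w'\}$, and put
$D(y)=D(w)\cup D(w')\cup\{y\}$. Give $y$ a layer which makes $D(y)$ a
$\tau$-graph, and abandon $S$ if there is none. Note that $|D(y)\setminus S|<2^d$.

\item {\em Test the result.} For $\tau=(r,F)$, abandon $S$ unless $G[U_d]$ is a
$\tau$-graph, which is tested by Lemma~\ref{lem:basic}b). For the grid type,
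abandon $S$ if $G[U_d]$ or its complement has a forcing sequence of at most $k^2$
steps from some $(u,v)$ to $(v,u)$.

\item {\em Look for a crossing.} Order $U_{r+1}$ arbitrarily, and let $x$ be its
last vertex. On the graph induced by each proper prefix, run $\ca A$ for at most
$tn^4$ steps with the sentence ``there is a $\tau$-crossing of order~$m$''. If
some run answers yes, delete $x$ from $G$ and stop.
\end{enumerate}

There are $O_\tau(n^4)$ seeds. The search for forcing sequences takes time
$O(n^3)$ from each oriented edge. Hence steps 2--4 take time $O_{\tau,k,t}(n^5)$
per seed, and the rule takes time $O_{\tau,k,t}(n^9)$.

\begin{lem}\label{lem:safe}
Let $G$ be any graph. If $\ca R(\tau,t)$ deletes $x$, then $G$ and $G-x$ contain
the same graphs with at most $k$ vertices.
\end{lem}
\begin{proof}
By step~3 and Proposition~\ref{prop:gallai}a), any at most $k$ vertices of $U_d$
induce a $\tau$-graph. We claim that $U_{r+1}\setminus\{x\}$ contains a
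$\tau$-crossing $K$ of order $k$ whose layers agree with those of~$U_d$. This is
clear for the grid type. Otherwise $G[U_d]$ is a $\tau$-graph. By the choice of
$m$ and Lemma~\ref{lem:rigid}, the crossing detected in step~4 has a straight or
reversed subcrossing of order~$k$, and in the latter case we transpose it.

Let $x\in Z\subseteq V(G)$ and $|Z|\le k$. The $k$ sets $U_{j+1}\setminus U_j$
for $r+1\le j<d$ are disjoint and avoid~$x$, so one of them avoids~$Z$. For this
$j$, no vertex of $Z\setminus U_j$ splits a layer of~$U_j$. By
Lemma~\ref{lem:basic}c), $G[Z\cap U_j]$ has a layer-preserving embedding in~$K$.
Together with the identity on $Z\setminus U_j$, it embeds $G[Z]$ in $G-x$.
\end{proof}

To see that the time limit in step~4 suffices, we need a local form of
Theorem~\ref{thm:DMT}. A graph is {\em $t$-locally in} a class $\ca D$ if all its
induced subgraphs with at most $t$ vertices belong to~$\ca D$.

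\begin{lem}\label{lem:local}
For every monadically dependent class $\ca D$ and sentence $\psi$ there is $t$
such that $\ca A$ decides $\psi$ within $tn^4$ steps on every $n$-vertex graph,
$n\ge1$, that is $t$-locally in~$\ca D$.
\end{lem}
\begin{proof}
Otherwise choose a counterexample $G_t$ for each~$t$. Consider one of the
families of crossings in Theorem~\ref{thm:patterns}. Its members of some order
are not in $\ca D$, and so they are contained in only finitely many of the
graphs~$G_t$. Hence the members contained in the graphs $G_t$ have bounded order.
By Theorem~\ref{thm:patterns}, the class $\{G_t:t\ge1\}$ is monadically
dependent. This contradicts Theorem~\ref{thm:DMT}.
\end{proof}

\begin{lem}\label{lem:progress}
Let $\ca C$ be tame. For every type $\tau$ there are $M_\tau$ and $t_\tau$,
depending also on $\ca C$ and~$k$, such that $\ca R(\tau,t)$ deletes a vertex
whenever $t\ge t_\tau$ and $G\in\ca C$ contains a $\tau$-crossing of
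order~$M_\tau$.
\end{lem}
\begin{proof}
Let $\ca D$ consist of the graphs of $\ca X_\tau$ with no $\tau$-crossing of
order $m+1$. It is monadically dependent by Lemma~\ref{lem:minimal}. Let $t_\tau$
be given by Lemma~\ref{lem:local} for $\ca D$ and the sentence of step~4, and put
$c=\max(t_\tau,k^2+2)$. Apply Lemma~\ref{lem:centre} with the order $m+3$ and
$s=2^dc$. This defines $M_\tau$ and gives a crossing $K_0$ of order $m+3$ in~$G$.
Let $S$ be the seed of its first and last rows and columns. For $|X|\le s$, let
$U(X)$ be a $\tau$-module of $G[V(K_0)\cup X]$ around~$K_0$. By
Lemma~\ref{lem:force}, it is also a module around every derivation from $S$ which
lies in $V(K_0)\cup X$.

The seed $S$ is listed in step~1. Indeed, a vertex $y$ splitting a layer $\ell$
of $S$ with $1<\ell<r$ belongs to $U(\{y\})$. By (C2) it is a partner of one of
the two vertices of this layer, and so $y\in S$.

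Step~2 does not abandon~$S$. When $y$ is processed, put $X=D(y)\setminus S$. Then
$U(X)$ is a module around both $D(w)$ and $D(w')$. It therefore contains~$y$, and
its layer for $y$ is a valid choice.

Now let $Y\subseteq U_d$ have at most $c$ vertices, and put
$X=\bigcup_{y\in Y}D(y)\setminus S$. Then $U(X)$ is a module around~$Y$, and so
$Y$ induces a $\tau$-graph. A forcing sequence of $k^2$ steps involves at most
$k^2+2$ vertices, and hence step~3 does not abandon~$S$. The same modules show
that the layers of $U_d$ and of $K_0$ agree on their common vertices. By
Lemma~\ref{lem:reach}, $U_{r+1}$ contains a $\tau$-crossing of order $m+1$.

Deleting a vertex from a crossing of order $m+1$ leaves a crossing of order~$m$.
So the shortest prefix of $U_{r+1}$ containing a $\tau$-crossing of order $m$ is
proper, and contains none of order $m+1$. It is $t_\tau$-locally in $\ca D$ by
the previous paragraph. Thus $\ca A$ answers yes on it within the time limit.
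\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
We may assume that $G$ is nonempty. The algorithm runs in stages $t=1,2,\dots$.
In stage $t$, it applies the rules $\ca R(\tau,t)$ for the finitely many types
with $r\le t$, until none of them deletes a vertex. It then runs $\ca A$ on
$\phi$ and the current graph $G'$ for at most $t|V(G')|^4$ steps. If this run
finishes, its answer is returned. The answer is correct by Lemma~\ref{lem:safe}.
Some stage returns an answer, since $\ca A$ halts on each of the finitely many
induced subgraphs of~$G$. Stage $t$ takes time $O_{\phi,t}(n^{10})$.

Let $\ca C$ be tame. We bound the number of stages for $G\in\ca C$. Let $\ca D$
consist of the graphs of $\ca C$ which, for every $\tau$, contain no
$\tau$-crossing of order~$M_\tau$. This class is monadically dependent by (T1)
and Theorem~\ref{thm:patterns}. Let $t_0$ be given by Lemma~\ref{lem:local} for
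$\ca D$ and~$\phi$. Let $t^*$ be the maximum of $t_0$ and of the numbers $t_\tau$
over the types with $r\le t_0$.

Consider the graph $G'$ left by the rules in stage~$t^*$. By
Lemma~\ref{lem:progress}, it contains no $\tau$-crossing of order $M_\tau$ with
$r\le t_0$. Crossings with $r>t_0$ have more than $t_0$ vertices. Hence $G'$ is
$t_0$-locally in~$\ca D$, and the run of $\ca A$ finishes. The number $t^*$
depends only on $\ca C$ and~$\phi$.
\end{proof}

\section{Hardness for the Remaining Classes}\label{sec:hard}

\begin{thm}\label{thm:hard}
For every marked frame $\Phi$, induced subgraph isomorphism on $\ca C_\Phi$ is
$W[1]$-hard. Unless ETH fails, it cannot be solved in time
$f(k)\cdot n^{o(k/\log k)}$, where $k$ is the number of vertices of the pattern.
\end{thm}

The proof has two ingredients. The first is a gadget which no embedding can move
away from the frame. The idea is borrowed from Pouzet's kernel of a relational
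structure~\cite{Pouzet}, and from the use of cores in~\cite{Grohe}. We call a
vertex of a frame {\em active} if it splits a layer of the crossing.

\begin{lem}\label{lem:anchor}
For every marked frame $\Phi$ there are a frame $\Psi$ on a set $Z$ and a number
$m_0$ such that $\ca C_\Psi=\ca C_\Phi$, some vertex of $Z$ is active, and every
embedding of $\Psi[m_0]$ in any $\Psi[m]$ maps $Z$ onto~$Z$.
\end{lem}
\begin{proof}
Let $\Phi^-$ be $\Phi$ without its active vertices. We first show that
$\ca C_{\Phi^-}\ne\ca C_\Phi$. Suppose otherwise, and let $m\ge3$. For large $M$,
take an embedding $f$ of $\Phi[M]$ in some $\Phi^-[M']$, and let $K^*$ be the
crossing of the latter graph. Boundedly many vertices of the crossing of
$\Phi[M]$ are mapped outside~$K^*$; discard their rows and columns. By the Ramsey
theorem, we can further restrict $f$ to a copy of $\Phi[m]$ in which each layer
of each quadrant is mapped into a single layer of~$K^*$. For $\tau=(r,F)$, each
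quadrant is straight or reversed by Lemma~\ref{lem:rigid}, and all four are alike
since neighbouring quadrants share roots. Transposing $K^*$ if necessary, we may
assume that they are straight. Now, for every type, $f^{-1}(K^*)$ with the layers
of $K^*$ is a $\tau$-module around the crossing of $\Phi[m]$. Such a module
restricts to one for every smaller~$m$. So $\Phi$ is plain, a contradiction.

Delete vertices from $\Phi$ one by one, as long as the class $\ca C_\Phi$ does
not change, and call the result~$\Psi$. By the previous paragraph, $\Psi$ still
has an active vertex. By minimality, there is $m_0$ such that $\Psi[m_0-1]$
belongs to $\ca C_{\Psi-z}$ for no $z\in Z$. In other words, every copy of
$\Psi[m_0-1]$ in any $\Psi[m]$ includes~$Z$. Let $f$ embed $\Psi[m_0]$ in
$\Psi[m]$. For each vertex $v\notin Z$, the graph $\Psi[m_0]-v$ contains
$\Psi[m_0-1]$, so its image includes $Z$ and $f(v)\notin Z$. Therefore $f(Z)=Z$.
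\end{proof}

The second ingredient is a hard problem on permutations. Similar variants of
pattern matching are known to be hard~\cite{BL,GM,BKM}, and our gadgets follow
those of~\cite{BKM}. We need a version which tolerates symmetries and
non-injective maps.

A {\em coloured permutation} has its points coloured $1$ and $2$ so that colour
$1$ precedes colour $2$ in $\ltr$. A map $g:P\to Q$ between coloured permutations
is {\em admissible} if
\begin{itemize}\parskip0pt
\item $g$ preserves all colours or exchanges the two colours, and
\item $g$ is nondecreasing in both orders, after possibly swapping the two orders
of $Q$ and possibly reversing both.
\end{itemize}

\begin{lem}\label{lem:csp}
From a binary CSP instance with $q$ constraints one can compute in polynomial
time coloured permutations $P,Q$ such that $P$ is simple, uses both colours, has
at least four and at most $O(q)$ points, and the following hold. If the instance
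is satisfiable, then $P$ is a coloured subpermutation of~$Q$. If there is an
admissible map $P\to Q$, then the instance is satisfiable.
\end{lem}
\begin{proof}
For every variable $u$ and value $t$, the permutation $Q$ has two points
$d^-_{u,t}$ and $d^+_{u,t}$. They belong to the {\em row block} $A_u$ and to the
{\em column block} $B_u$, and have value $t$ in both. For every
$(t,t')\in R_{uv}$, it has a point which belongs to $A_u$ with value~$t$, and to
$B_v$ with value~$t'$. We add points $s_0,\dots,s_h$, and points
$z_1,\dots,z_{2h}$ which are the only ones of colour~$2$. The orders are
\begin{align*}
\ltr:\quad& s_0,\,A_1,\,s_1,\,A_2,\,\dots,\,A_h,\,s_h,\,z_1,\,z_2,\,\dots,\,z_{2h},\\
\ltc:\quad& s_h,\,z_{2h},\,s_{h-1},\,z_{2h-1},\,\dots,\,s_0,\,z_h,\,
 B_1,\,z_{h-1},\,B_2,\,\dots,\,z_1,\,B_h.
\end{align*}
Row blocks are sorted by increasing value and column blocks by decreasing value.
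Among the points of a block with the same value, $d^-$ comes first and $d^+$
last. The rest are sorted by the index of their other block, and then by their
value in it. Let $P$ be the result of the same construction with a single value
$1$ and with every $R_{uv}$ replaced by $\{(1,1)\}$. A satisfying assignment
selects a copy of $P$ in~$Q$.

Let $X\subseteq P$ be an interval of both orders with $|X|\ge2$. If $X$ has both
colours, then it contains $s_h$ and $z_1$ by $\ltr$, hence $s_0$ and $z_{2h}$ by
$\ltc$, and hence everything. Otherwise $X$ lies in one block~$B_v$. It then
avoids $s_0,\dots,s_h$, and so lies in one row block. This forces
$X=\{d^-_{v,1},d^+_{v,1}\}$. However, the point of a constraint on $v$ lies
between these two in one of the orders. Thus $P$ is simple.

Let $g$ be admissible. In both $P$ and $Q$, the colour changes once along $\ltr$,
while $\ltc$ consists of $4h+1$ maximal monochromatic runs. Hence the orders are
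not swapped, and $g$ maps the runs of $P$ into distinct runs of~$Q$, in the same
or in the opposite order. The first and the last run have colour~$1$, so colours
are preserved. Since colour $1$ precedes colour $2$ in $\ltr$, the orders are not
reversed either.

Consequently $g(s_u)=s_u$ and $g(B_u)\subseteq B_u$, and then
$g(A_u)\subseteq A_u$, for all~$u$. The points $g(d^-_{u,1})$ and $g(d^+_{u,1})$
lie in $A_u\cap B_u$; let $t^-,t^+$ be their values. We have $t^-\le t^+$ by
$\ltr$ and $t^-\ge t^+$ by $\ltc$. Call the common value~$t_u$. The point of $P$
for a constraint $(u,v)$ lies between $d^-_{u,1}$ and $d^+_{u,1}$ in $\ltr$, and
between $d^-_{v,1}$ and $d^+_{v,1}$ in $\ltc$. Its image shows that
$(t_u,t_v)\in R_{uv}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $\Psi,Z,m_0$ from Lemma~\ref{lem:anchor} and an active vertex $x\in Z$. The
adjacency of $x$ to some layer $\ell$ differs between two neighbouring quadrants.
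After transposing the frame if necessary, these are $I_1\times J_\nu$ and
$I_2\times J_\nu$ for some~$\nu$. In particular, $\ell\le r$. Let $N$ be a large
constant depending only on $\Psi$ and~$m_0$.

For a coloured permutation $Q$, we define an induced subgraph $G(Q)$ of a
sufficiently large $\Psi[m]$. It includes the {\em anchor}, which is the copy of
$\Psi[m_0]$ on $Z$ and the first $m_0$ indices of each of $I_1,I_2,J_1,J_2$. Each
point $\alpha\in Q$ of colour $\mu$ gets $N$ further consecutive rows of $I_\mu$
and $N$ further consecutive columns of~$J_\nu$. These groups are disjoint, and
are arranged according to $\ltr$ and $\ltc$. The subcrossing on the rows and
columns of $\alpha$ is the {\em cluster} of~$\alpha$. The graph $G(Q)$ is induced
by the anchor and all the clusters.

Given a CSP instance, we take $P,Q$ from Lemma~\ref{lem:csp} and output the
pattern $G(P)$ and the host $G(Q)$. Both belong to $\ca C_\Phi$, and the pattern
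has $O(q)$ vertices. If the instance is satisfiable, then $G(Q)$ contains $G(P)$.
It remains to turn an embedding $f$ of $G(P)$ in $G(Q)$ into an admissible map.

From the cluster of each $\alpha\in P$, discard the rows and columns of the
boundedly many vertices mapped into the anchor. By the Ramsey theorem, we then
find a subcrossing $K_\alpha$ of order $3$ each of whose layers is mapped into a
single layer, and into clusters of a single colour. We number its rows and
columns $1,2,3$. Its middle path $\pi_{22}$ is mapped into one cluster, by
Lemma~\ref{lem:rigid} or trivially for the grid type. Let $g(\alpha)\in Q$ be the
point of that cluster.

\begin{claim}\label{cl:alike}
For $\tau=(r,F)$, the map $f$ is straight on all $K_\alpha$ or reversed on all
$K_\alpha$.
\end{claim}
\begin{proof}
Suppose that $K_\alpha$ is straight and $K_\beta$ is reversed, so that
$\tau=\tau^T$. Let $r\ge2$. Choose $a,p$ in layers $0,1$ of $K_\alpha$, and
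$a',p'$ in layers $0,1$ of $K_\beta$. Exactly one of $ap'$ and $a'p$ is an edge.
By (C2), the adjacencies of their images are $F(0,r)$ and $F(r+1,1)$. These are
equal, a contradiction.

Let $r=1$. By the connectivity in Proposition~\ref{prop:gallai}b), we may assume
that the orders of $P$ disagree on $\alpha,\beta$. Let $a$ be the root $a_2$ of
$K_\alpha$, and let $b$ be the root $b_2$ of $K_\beta$. If $\alpha\ltr\beta$,
consider the vertices $p^1_{11}$ of $K_\alpha$ and of $K_\beta$. Then $a$ is
adjacent only to the second and $b$ only to the first. If $\beta\ltr\alpha$,
consider the two vertices $p^1_{22}$. Then $a$ is adjacent only to the first and
$b$ only to the second. In both cases $f(a)$ and $f(b)$ lie in layer $0$ and have
incomparable neighbourhoods in layer~$1$, contrary to (C1).
\end{proof}

\begin{claim}
The map $g$ is admissible.
\end{claim}
\begin{proof}
We start with the orders. For the grid type, the vertices $p_{22}$ of the
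subcrossings $K_\alpha$ induce the graph of~$P$. The two lexicographic orders on
their images define the same graph, and they refine the orders of the clusters.
So Proposition~\ref{prop:gallai}b) gives the required monotonicity.

For $\tau=(r,F)$, let $\alpha\ltr\beta$. The root $a_3$ of $K_\alpha$ is adjacent
to $p^1_{22}$ of $K_\beta$, but not to $p^1_{22}$ of $K_\alpha$. Hence
$g(\alpha)\le_{\mathrm{row}}g(\beta)$ in the straight case of
Claim~\ref{cl:alike}, and $g(\alpha)\le_{\mathrm{col}}g(\beta)$ in the reversed
case. The argument for $\alpha\ltc\beta$ is symmetric.

We turn to the colours. Let $y_\alpha$ be the vertex $p^\ell_{22}$ of $K_\alpha$
if $\ell\ge1$, and its root $a_2$ if $\ell=0$. Then $x$ is adjacent to $y_\alpha$
exactly for the points $\alpha$ of one of the two colours. All the images
$f(y_\alpha)$ lie in one layer $\ell'$, and $f(x)\in Z$ by
Lemma~\ref{lem:anchor}. All clusters have their columns in~$J_\nu$. So the
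adjacency of $f(x)$ to layer $\ell'$ of a cluster depends only on the colour of
the cluster, and it would be constant if $\ell'=r+1$. It follows that
$\ell'\le r$, and that points $\alpha$ of different colours have their
$f(y_\alpha)$ in clusters of different colours.

Finally, the cluster of $f(y_\alpha)$ has the colour of $g(\alpha)$. This is
clear if $\ell\ge1$. If $\ell=0$, then $\ell'=0$, and the row of $f(a_2)$ lies
between the rows of $f(p^1_{12})$ and $f(p^1_{22})$. These two rows are in the
same set $I_\mu$ by the choice of~$K_\alpha$.
\end{proof}

By Lemma~\ref{lem:csp}, the reduction is correct. It runs in polynomial time and
changes the parameter linearly, which gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Tame classes are covered by Theorem~\ref{thm:algo}, and classes violating (T2) by
Theorem~\ref{thm:hard}. If (T1) fails for some $r$, let $\ca C'\subseteq\ca C$
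consist of the induced subgraphs of the flipped star and clique $r$-crossings
in~$\ca C$. It is not monadically dependent by Theorem~\ref{thm:patterns}.
Adjacency in these graphs is a Boolean combination of the layers and of the
equivalences ``same row'' and ``same column'', and so $\ca C'$ is edge-stable.
Hence Theorem~\ref{thm:stable} applies.
\end{proof}

\section{Geometric and Other Special Classes}\label{sec:special}

We first exhibit classes on which Theorem~\ref{thm:algo} goes beyond monadic
dependence.

\begin{cor}\label{cor:minimal}
For every type $\tau$, the class $\ca X_\tau$ is tame. Thus \EFO model checking
is FPT on it, while \FO model checking is $AW[*]$-hard.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:minimal}, every proper hereditary subclass of $\ca X_\tau$ is
monadically dependent. A failure of (T1) would give an edge-stable, hence proper,
subclass which is not. A marked frame $\Phi$ with
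$\ca C_\Phi\subseteq\ca X_\tau$ would give another such subclass, namely
$\ca C_{\Phi^-}$ from the proof of Lemma~\ref{lem:anchor}. Hardness of \FO
follows from Theorem~\ref{thm:patterns} and~\cite{DMT24}.
\end{proof}

There are infinitely many of these classes. For $F=0$ and $r\ge2$, an induced
cycle longer than $4$ uses exactly one root on each side by (C1), and so the
lengths of the induced cycles in $\ca X_\tau$ are $4$ and $2r+2$.

To {\em substitute} a graph $H$ for a vertex $v$ means to replace $v$ with a copy
of $H$, all of whose vertices are joined to the neighbours of~$v$.

\begin{cor}\label{cor:subst}
A hereditary class closed under substitution is tame if and only if it is
monadically dependent or it is the class of permutation graphs.
\end{cor}
\begin{proof}
Only the forward implication is left to prove. Let $\ca C$ be tame and not
monadically dependent. Then $\ca X_\tau\subseteq\ca C$ for some~$\tau$. Let
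$H\in\ca C$. In a $\tau$-crossing of order $2m+1$, substitute $H$ for the first
vertex of the middle path, and delete the rest of the middle row and column. This
gives $\Phi[m]\in\ca C$ for a frame $\Phi$ on $V(H)$ all of whose vertices are
active. The frame is plain, and a module around the crossing includes $V(H)$. So
$H\in\ca X_\tau$, and $\ca C=\ca X_\tau$.

By substitution, $\ca C$ contains the disjoint union of $r+3$ cliques of size
$r+3$. This graph cannot be partitioned into $r+2$ cliques and independent sets.
Hence $\tau$ is the grid type.
\end{proof}

Following~\cite{HPR}, a graph {\em represents consecutive neighbourhoods} of
order $m$ if it has distinct vertices $v_1,\dots,v_m$ and, for all $i<j$, a
further vertex $w_{ij}$ adjacent to $v_u$ exactly when $i\le u\le j$.
Theorem~4.1 of~\cite{HPR} derives hardness of full \FO from this property and
from closure under duplication of vertices. We get the following for \EFO, with
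no need for duplication.

\begin{cor}\label{cor:geom}
Let $\ca C$ be a hereditary class which, for every $m$, contains a graph
representing consecutive neighbourhoods of order $m$ or the complement of one. If
some permutation graph is not in $\ca C$, then \EFO model checking is
$W[1]$-hard on~$\ca C$.
\end{cor}
\begin{proof}
The assumptions and the conclusion are invariant under complementation. So we may
assume that graphs of $\ca C$ themselves represent consecutive neighbourhoods of
all orders. By Ramsey's theorem for pairs and quadruples of indices, we may also
assume that the $v_u$ form a clique or an independent set, and that the adjacency
of two vertices $w_{ij}$ with four distinct ends depends only on whether their
intervals are disjoint, overlapping or nested.

Consider intervals with pairwise distinct ends which all contain the middle of
$[1,m]$. Their left and right ends can be ordered arbitrarily. If overlapping and
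nested pairs had different adjacency, $\ca C$ would contain all permutation
graphs. So these vertices form a clique or an independent set. Going leftwards
from the middle, reserve for each $i=1,2,\dots$ a vertex $v_u$ as $a_i$, followed
by the left ends of all the $p^1_{ij}$. Going rightwards, reserve in the same way
the roots $b_j$ and the right ends. This gives arbitrarily large crossings of a
type $(1,F)$.

Suppose that $\ca C$ is tame, and let $K_0$ be the middle subcrossing of order
$2$ from Lemma~\ref{lem:centre} with $s=4$. In the construction, leave four
unused indices $u,\dots,u+3$ next to the root $a_2$ of~$K_0$. Put
$X=\{v_u,v_{u+2},w_{u,u+1},w_{u+2,u+3}\}$ and take the corresponding module. The
vertices $v_u$ and $v_{u+2}$ split layer $1$ of $K_0$ as $a_2$ does, and their
neighbourhoods there are incomparable with that of~$b_2$. So they lie in layer
$0$ of the module. The other two vertices of $X$ split $\{v_u,v_{u+2}\}$, and so
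they lie in layer~$1$. They do so in opposite ways, which contradicts (C1). Hence
$\ca C$ is not tame, and Theorem~\ref{thm:main} applies.
\end{proof}

For every small $\varepsilon>0$, the proof of \cite[Corollary~4.2]{HPR} verifies
the first assumption for circular-arc graphs whose arcs are within $\varepsilon$
of a half-circle, for unit-box graphs in a square of side $2+\varepsilon$, and
for unit-disk graphs in a $(1+\varepsilon)\times2$ rectangle. These classes have
bounded independence number, so they miss a permutation graph, and unlabelled
\EFO is $W[1]$-hard on each of them. For unit boxes, this was proved
in~\cite{HPR} with a square of side~$3$. Interval graphs miss $C_4$, and so their
hardness~\cite{MS} is another special case.

\section{Conclusions}\label{sec:conclu}

We have determined the hereditary graph classes on which \EFO model checking,
and with it induced subgraph isomorphism, is fixed-parameter tractable. The list
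of obstructions is that for full \FO with one change: an ordered crossing is an
obstruction only together with a marked frame.

We have not tried to optimize the exponent~$10$. The dependence on the formula is
not effective, since it comes from Theorem~\ref{thm:DMT} and from the compactness
argument of Lemma~\ref{lem:local}. We close with three questions.
\begin{itemize}\parskip0pt
\item Can the dependence on the formula be made computable when the bounds in
(T1) and (T2) are computable?
\item Is tameness decidable for classes given by finitely many forbidden induced
subgraphs?
\item Does the dichotomy extend to hereditary classes of binary structures, and
in particular to posets?
\end{itemize}

\end{document}
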